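\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Jordan blocks at zero for Anosov flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the possible algebraic multiplicities of the Pollicott-Ruelle resonance at zero for the time changes of an Anosov flow on a closed 3-manifold. For a transitive flow we show that a generic time change is semisimple on 1-forms, as conjectured by Ceki\'c and Paternain. We also show that every Jordan structure compatible with the geometric multiplicity is realised by a $C^0$-dense set of time changes. For any Anosov flow with orientable stable and unstable bundles, transitive or not, we then compute the generic order of vanishing at zero of the Ruelle zeta function and list all the other orders that occur. Finally, we construct volume preserving Anosov flows with zero helicity.
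\end{abstract}

\maketitle

\section{Introduction}

The order of vanishing at zero of the Ruelle zeta function of an Anosov flow is an alternating sum of algebraic multiplicities of resonant forms. For transitive flows in dimension three the corresponding geometric multiplicities are known. The subject of this paper is the difference between the two.

Let $X$ be a smooth Anosov vector field on a closed connected 3-manifold $M$, with flow $\varphi_t$ and splitting $TM=\R X\oplus E_s\oplus E_u$. Write $E_u^*$ and $E_s^*$ for the annihilators of $\R X\oplus E_u$ and $\R X\oplus E_s$, and $\Omega_0^k$ for the bundle of $k$-forms killed by $\iota_X$. The resonant and co-resonant 1-forms at zero are
\[
\Res=\{u\in\D'_{E_u^*}(M;\Omega_0^1):\Lie_Xu=0\},\qquad
\Res_*=\{v\in\D'_{E_s^*}(M;\Omega_0^1):\Lie_Xv=0\},
\]
where the subscript on $\D'$ bounds the wavefront set. (If $M$ is not orientable, $v$ takes values in the orientation line bundle.) These spaces have the same finite dimension $b$. Let $m_k$ be the dimension of the generalised kernel of $\Lie_X$ on $\D'_{E_u^*}(M;\Omega_0^k)$. Then $m_1\geq b$, and $X$ is called \emph{1-semisimple} if $m_1=b$.

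Dyatlov and Zworski \cite{DZ17} proved that $m_1=b=b_1(M)$ for contact flows. Suppose more generally that $X$ preserves a volume form $\Omega$, and put $\omega=\iota_X\Omega$. If $\omega=d\tau$ is exact, $X$ is called \emph{null-homologous}, and its \emph{helicity} is $\mathcal H(X)=\int_M\tau(X)\,\Omega$. Ceki\'c and Paternain \cite[Theorem 1.2]{CP20} showed that
\begin{equation}\label{eq:CP}
b=\begin{cases}
b_1(M)-1&\text{if }[\omega]\neq0,\\
b_1(M)&\text{if }[\omega]=0\text{ and }\mathcal H(X)\neq0,\\
b_1(M)+1&\text{if }[\omega]=0\text{ and }\mathcal H(X)=0.
\end{cases}
\end{equation}
In \cite[Theorem 1.1]{CP25} they extended this to transitive flows, in terms of the two SRB measures. There $b=b_1(M)-1$ if both winding cycles are non-zero, $b=b_1(M)+1$ if both winding cycles and the helicity vanish, and $b=b_1(M)$ otherwise.

A time change $X/f$, with $f$ smooth and positive, has the same $\Res$ and $\Res_*$. Its Lie derivative on 1-forms therefore has exactly $b$ Jordan blocks at zero. Their sizes may depend on $f$: by \cite[Theorem 1.4]{CP20}, some time change of the geodesic flow of a hyperbolic surface is not 1-semisimple. Our first result describes the sizes that occur.

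\begin{theorem}\label{thm:jordan}
Let $X$ be a transitive Anosov vector field on a closed 3-manifold $M$.
\begin{enumerate}
\item The map $\Res\otimes\Res_*\ni u\otimes v\mapsto u\wedge v$ is injective.
\item The set of $f$ for which $X/f$ is 1-semisimple is open and dense in $C^\infty(M;\R_{>0})$.
\item Let $k_1,\dots,k_b$ be any positive integers. The set of $f$ for which $\Lie_{X/f}$, acting on $\Omega^1_0$, has Jordan blocks at zero of sizes $k_1,\dots,k_b$ is dense in $C^\infty(M;\R_{>0})$ for the $C^0$ topology.
\end{enumerate}
\end{theorem}

Item (2) is \cite[Conjecture 1.3]{CP25}, and item (1) answers the question posed after that conjecture. The conjecture was known for contact flows \cite{DZ17}, for certain perturbations \cite{CP20,CP25}, and for flows with smooth weak bundles, such as quasi-Fuchsian flows \cite{CP25}. By (2), the $C^0$ topology in (3) cannot be replaced by the $C^\infty$ topology. Jordan blocks at zero also appear for geodesic flows of hyperbolic 3-manifolds \cite{CDDP} and for non-unitary twists, as shown by Humbert and Tao \cite{HT26}.

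No example of the third case of \eqref{eq:CP} was known in \cite{CP20,CP25}. We find one among the flows of Handel and Thurston \cite{HT80}.

\begin{theorem}\label{thm:helicity}
There is a smooth volume preserving Anosov flow on a closed 3-manifold, with orientable stable and unstable bundles, which is null-homologous and has zero helicity.
\end{theorem}

\subsection{Ruelle zeta function}
Let $\zeta_X(s)=\prod_\gamma(1-e^{-sl_\gamma})$, where $\gamma$ runs over the primitive closed orbits and $l_\gamma$ is the period. If $E_s$ and $E_u$ are orientable, then $\zeta_X$ continues meromorphically to $\mathbb C$ and
\begin{equation}\label{eq:order}
\ord_0\zeta_X=m_1-m_0-m_2,
\end{equation}
see \cite{DZ16,DZ17}. For the zeta function we can dispense with transitivity, a case left open in \cite{CP25}.

Each basic set $\Lambda$ of $X$ has a connected isolating block $U$ with boundary transverse to the flow (see Section \ref{sec:blocks}). Orbits enter $U$ through $\partial_-U$ and leave through $\partial_+U$. If $\Lambda$ is an attractor or a repeller, let $\mu_\Lambda$ be its SRB measure for $X$ or $-X$ respectively. Put $\epsilon(\Lambda)=0$ if $\int\theta(X)\,d\mu_\Lambda=0$ for every closed 1-form $\theta$ on $U$, and $\epsilon(\Lambda)=1$ otherwise. Define
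\begin{equation}\label{eq:bLambda}
b(\Lambda)=\begin{cases}
b&\text{if }\Lambda=M,\\
b_1(U)-\epsilon(\Lambda)&\text{if }\Lambda\neq M\text{ is an attractor or a repeller},\\
\dim H^1(\overline U,\partial_-U;\R)&\text{otherwise},
\end{cases}
\end{equation}
and
\[
n(X)=\sum_\Lambda b(\Lambda)-\#\{\text{attractors}\}-\#\{\text{repellers}\}.
\]
In the transitive case $M$ is both an attractor and a repeller, so $n(X)=b-2$.

\begin{theorem}\label{thm:zeta}
Let $X$ be any Anosov vector field on a closed 3-manifold, with $E_s$ and $E_u$ orientable.
\begin{enumerate}
\item $\ord_0\zeta_{X/f}\geq n(X)$ for all $f\in C^\infty(M;\R_{>0})$, with equality on an open and dense set.
\item If $b(\Lambda)>0$ for some basic set $\Lambda$ which is not a single closed orbit, then every integer $n\geq n(X)$ equals $\ord_0\zeta_{X/f}$ for a $C^0$-dense set of $f$.
\item If there is no such basic set, then $\ord_0\zeta_{X/f}=n(X)$ for all $f$.
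\end{enumerate}
\end{theorem}

Together with \eqref{eq:CP} and Theorem \ref{thm:helicity}, this shows that the bounds in \cite[Corollary 1.6]{CP20} are generically attained, and that they are the only restriction when $b>0$.

\begin{corollary}
For a volume preserving Anosov flow with orientable $E_s$ and $E_u$, the zeta function of a generic time change vanishes at zero to order $b_1(M)-3$, $b_1(M)-2$ or $b_1(M)-1$ in the three cases of \eqref{eq:CP}. The last case does occur. If $b>0$, every larger order is attained by some time change.
\end{corollary}

For example, the orders attained by the time changes of the geodesic flow of an oriented negatively curved surface $\Sigma$ are exactly the integers $n\geq-\chi(\Sigma)$. We do not treat flat twists or higher dimensions.

The proofs use time changes supported on orbit segments that turn $n$ times around a closed orbit $\gamma$. As $n\to\infty$, such a perturbation behaves like an operator of rank one, which sees $u$ only on the stable manifold of $\gamma$ and $v$ only on its unstable manifold. These manifolds are smooth, so the poor transverse regularity of the invariant foliations is no obstacle. The perturbation also carries a factor $e^{-snl_\gamma}$, and by combining several values of $n$ we can prescribe any finite jet in $s$.

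\medskip

Section \ref{sec:prelim} contains the background and localises the resolvent to a block. In Section \ref{sec:res} we compute the resonant spaces of a block and show that they are determined by their restrictions to one leaf. Section \ref{sec:orbit} studies the passage near a closed orbit. Theorems \ref{thm:jordan} and \ref{thm:zeta} are proved in Section \ref{sec:time}, and Theorem \ref{thm:helicity} in Section \ref{sec:ex}.

\section{Preliminary results}\label{sec:prelim}

We use the basic theory of hyperbolic flows as presented in \cite{FH19}. Whenever $X$ is not transitive, we assume that $E_s$ and $E_u$ are orientable.

\subsection{Microlocal analysis}\label{sec:micro}
Let $\Gamma$ be a closed conic set. A sequence $w_n$ in $\D'_\Gamma$ is \emph{bounded} if it is weakly bounded and the following holds. For each cutoff $\chi$ in a chart and each closed cone $V$ with $(\supp\chi\times V)\cap\Gamma=\emptyset$, the functions $\widehat{\chi w_n}$ decay rapidly in $V$, uniformly in $n$. The sequence \emph{converges} if it is bounded and weakly convergent. Boundedness is equivalent to $\varepsilon_nw_n\to0$ for all scalar sequences $\varepsilon_n\to0$, so it is preserved by sequentially continuous linear maps. Smooth sections are sequentially dense in $\D'_\Gamma$. Pull-backs and products are sequentially continuous under the usual conditions on wavefront sets \cite[Section 8.2]{Ho}.

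Let $j$ range over a $C^\infty$-compact family of embeddings of a disc whose conormal bundles avoid $E_u^*$. In a chart, the restriction of $w\in\D'_{E_u^*}$ to $j$ is given by
\[
\langle w\circ j,g\rangle=(2\pi)^{-3}\int\widehat w(\xi)\int e^{ij(a)\cdot\xi}g(a)\,da\,d\xi .
\]
Non-stationary phase shows that this is continuous in $j$, and that for some $C$ and $m$
\begin{equation}\label{eq:restriction}
|\langle w\circ j,g\rangle|\leq C\|g\|_{C^m},
\end{equation}
uniformly in $j$ and along bounded sequences of $w$. This applies to the local weak and strong stable leaves, which depend continuously on the base point in the $C^\infty$ topology.

\subsection{Pollicott-Ruelle resonances}
Put $P=\Lie_X$, acting on sections of $\Omega_0^k$. The resolvent
\[
R(s)=(P+s)^{-1}=\int_0^\infty e^{-st}\varphi_{-t}^*\,dt,\qquad \operatorname{Re}s\gg1,
\]
continues meromorphically to $\mathbb C$ as an operator $C^\infty\to\D'$. Its Laurent coefficients at zero extend to sequentially continuous operators on $\D'_{E_u^*}$, and those of the polar part have finite rank \cite{FS11,DZ16,DZ17}.

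Fix a smooth 1-form $\alpha$ with $\alpha(X)=1$. For sections $w$ of $\Omega_0^k$ and $v$ of $\Omega_0^{2-k}$, with wavefront sets in $E_u^*$ and $E_s^*$ respectively, set
\[
\langle w,v\rangle=\int\alpha\wedge w\wedge v .
\]
This bilinear pairing does not depend on $\alpha$, and $\langle Pw,v\rangle=-\langle w,Pv\rangle$. The transpose of $R(s)$ is the resolvent for $-X$. On $\Omega_0^k$ we have $\Lie_{X/f}=f^{-1}P$.

\subsection{Isolating blocks}\label{sec:blocks}
There is a smooth function $L$ which takes distinct constant values on the basic sets and satisfies $XL>0$ elsewhere (Conley's theorem; see \cite{FP19} for smoothness). Choose numbers $a_0<\min L<a_1<\dots<\max L<a_p$ separating these values. The \emph{block} $U=U_\Lambda$ is the component of the set $\{a_{i-1}<L<a_i\}$ that contains $\Lambda$. We put $\partial_-U=\partial U\cap\{L=a_{i-1}\}$ and $\partial_+U=\partial U\cap\{L=a_i\}$. Then $\Lambda$ is an attractor if and only if $\partial_+U=\emptyset$, and a repeller if and only if $\partial_-U=\emptyset$. If $X$ is transitive, $U=M$.

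Let $V$ be a union of components of $\{a_i<L<a_j\}$. Denote by $\D^k(V)$ the space of $w\in\D'_{E_u^*}(V;\Omega_0^k)$ that vanish near $\{L=a_i\}$. Bounded or convergent sequences are required to vanish on a common neighbourhood. Define $\D^k_*(V)$ in the same way using $-X$, that is, using $E_s^*$ and $\{L=a_j\}$. The pairing of $\D^k(V)$ with $\D_*^{2-k}(V)$ is well defined, because the supports meet in a compact set. Let $K^k(V)$ be the generalised kernel of $P$ on $\D^k(V)$, and let $\Res(V)$ and $\Res_*(V)$ be its kernels on $\D^1(V)$ and $\D^1_*(V)$.

A general theory of resonances in such a setting is due to Dyatlov and Guillarmou \cite{DG16}. What we need follows directly from the closed case.

\begin{lemma}\label{lem:block}
Let $U$ be the block of $\Lambda$.
\begin{enumerate}
\item The spaces $K^k(U)$ are finite dimensional, and $\dim\Res(U)=\dim\Res_*(U)$. There is a real, sequentially continuous linear operator $G$ on $\D^1(U)$ such that $PGw=w$ whenever $\langle w,\Res_*(U)\rangle=0$.
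\item $m_k=\sum_\Lambda\dim K^k(U_\Lambda)$.
\item If $\Lambda$ is not a repeller, $X$ is bijective on $\D^0(U)$. If $\Lambda$ is a repeller, $K^0(U)$ consists of the constants, and a smooth function $g$ lies in $X\D^0(U)$ if and only if $\int g\,d\mu_\Lambda=0$. Moreover, $\dim K^2(U)$ is $1$ if $\Lambda$ is an attractor and $0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
By analytic continuation and density, the Laurent coefficients of $R(s)$ preserve the property of being supported in $\{L\geq c\}$. For $w\in\D^k(V)$ and $c<a_j$, choose a cutoff $\chi(L)$ equal to $1$ on $\{L\leq c\}$ and to $0$ near $\{L\geq a_j\}$. Set $R_V(s)w=R(s)(\chi w)$ on $V\cap\{L<c\}$. This is independent of $\chi$, and defines a Laurent series which is a two-sided inverse of $P+s$ on $\D^k(V)$.

Let $\Pi$ be its residue and $R_H$ its constant term, so that $PR_H=R_HP=1-\Pi$. The operator $\Pi$ is a projector onto $K^k(V)$. It has finite rank, because its rank on each set $\{L<c\}$ is at most that of the residue of $R(s)$. Its transpose is the corresponding projector $\Pi_*$ for $-X$.

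(1) The pairing is non-degenerate on $\ran\Pi\times\ran\Pi_*$, so the two kernels have the same dimension. If $w$ annihilates $\Res_*(U)$, then $\Pi w\in P(\ran\Pi)$. Choose a linear map $G_0$ on $\ran\Pi$ with $PG_0=1$ on $P(\ran\Pi)$, and let $G$ be the real part of $R_H+G_0\Pi$.

(2) Consider the restriction map $K^k(\{L<a_i\})\to K^k(\{L<a_{i-1}\})$. For $u$ in the target and $\chi$ a cutoff as above, $\Pi(\chi u)$ agrees with $u$ on $\{L<c\}$, where $c$ is just below $a_{i-1}$. Both solve an ordinary differential equation $P^Ju=0$ along the orbits, so they agree on $\{L<a_{i-1}\}$. Hence the map is onto. The same equation shows that its kernel is $K^k(\{a_{i-1}<L<a_i\})$, and that components containing no basic set contribute nothing. Now sum over $i$.

(3) For $w\in C_c^\infty(U)$ and $s>0$, the function $sR_U(s)w$ is an average of $w$ along backward orbits, and is bounded by $\|w\|_\infty$. So the pole is at most simple. By Bowen and Ruelle \cite[Theorems 5.1 and 5.6]{BR75}, almost every backward orbit leaves $U$ if $\Lambda$ is not a repeller, and equidistributes towards $\mu_\Lambda$ if it is. Thus $\Pi w=0$ in the first case and $\Pi w=\int w\,d\mu_\Lambda$ in the second. This gives the claims on functions. The last claim follows by applying them to $-X$ and taking transposes.
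\end{proof}

\section{Resonant spaces}\label{sec:res}

\subsection{Dimensions}
We compute $H^1(\overline U,\partial_-U)$ with smooth forms on $U$ that vanish near $\partial_-U$. The next proof follows the pattern of \cite{DZ17,CP20}.

\begin{lemma}\label{lem:coh}
Suppose $\Lambda$ is not an attractor. Every $u\in\Res(U)$ can be written as $u=\theta+dF$, with $F\in\D^0(U)$ and $\theta$ smooth, closed and zero near $\partial_-U$. The map $u\mapsto[\theta]\in H^1(\overline U,\partial_-U)$ is injective. It is onto if $\Lambda$ is not a repeller, and otherwise its image is defined by $\int\theta(X)\,d\mu_\Lambda=0$.

Consequently $\dim\Res(U_\Lambda)=b(\Lambda)$ for every basic set $\Lambda$.
\end{lemma}

\begin{proof}
We have $du\in K^2(U)=0$. Take local primitives $F_j$ of $u$, equal to zero near $\partial_-U$, and a subordinate partition of unity $\chi_j$. Since $d$ is elliptic on functions, $F=\sum\chi_jF_j$ lies in $\D^0(U)$. The differences $F_i-F_j$ are locally constant, so $\theta=u-dF$ is smooth. Ellipticity also shows that $[\theta]$ depends only on $u$.

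If $[\theta]=0$, then $u=dF'$ with $F'\in\D^0(U)$ and $XF'=0$. So $F'$ is constant and $u=0$. A class $[\theta]$ is in the image exactly when $XF=-\theta(X)$ can be solved in $\D^0(U)$, and Lemma \ref{lem:block}(3) says when this is so.

This proves the dimension formula unless $\Lambda$ is an attractor. An attractor $\Lambda\neq M$ is a repeller for $-X$, and $\dim\Res(U)=\dim\Res_*(U)$. For $\Lambda=M$ the formula is the definition of $b$.
\end{proof}

\subsection{Restriction to stable leaves}
The following lemma is close in spirit to the horocyclic invariance of \cite[Section 4]{CP25} and to Weich's support theorem \cite{We17}. Its proof applies equally to forms with values in the orientation bundle.

\begin{lemma}\label{lem:leaves}
If the pull-back of $u\in\Res$ to every weak stable leaf vanishes, then $u=0$.
\end{lemma}

\begin{proof}
Let $c$ be a strong stable arc of unit length. The restriction $u|_c$ of the section $u$ annihilates $\R X\oplus E_s$. It can therefore be paired with any test density $Z$ on $c$ with values in the line bundle $\mathcal N=TM/(\R X\oplus E_s)$, which is smooth along stable leaves. By invariance,
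\[
\langle u|_c,Z\rangle=\langle u|_{\varphi_{-t}c},\varphi_t^*Z\rangle .
\]
Cover $\varphi_{-t}c$ by unit arcs $c_i$ with bounded overlap, and take a partition of unity that is uniformly bounded in $C^m$.

On $c_i$, the density $\varphi_t^*Z$ is the product of $Z\circ\varphi_t$ and two factors. These are the derivative of $\varphi_t$ along $c_i$, and the norm of $d\varphi_{-t}$ on $\mathcal N$, which is $O(e^{-\nu t})$ for some $\nu>0$. The logarithm of each factor has the form $\int_0^t q\circ\varphi_r\,dr$, with $q$ uniformly smooth along stable leaves. Since $\varphi_r$ contracts stable arcs exponentially in every $C^m$ norm, the derivatives of these logarithms are bounded uniformly in $t$. Hence
\[
\|\varphi_t^*Z\|_{C^m(c_i)}\leq Ce^{-\nu t}\operatorname{length}(\varphi_tc_i).
\]
Summing and using \eqref{eq:restriction}, we get $\langle u|_c,Z\rangle=O(e^{-\nu t})$. So $u|_c=0$ for every $c$.

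Locally, Lebesgue measure disintegrates along the strong stable arcs with conditional densities that are smooth and uniformly bounded in every $C^m$, see \cite[Theorem 7]{We17}. Take smooth sections $u_n\to u$ in $\D'_{E_u^*}$, pair them with a test section, and disintegrate. The integrals over the arcs are uniformly bounded by \eqref{eq:restriction}, and each tends to zero. By dominated convergence, $u=0$.
\end{proof}

\begin{prop}\label{prop:injective}
Suppose $\Lambda$ is not a single closed orbit, and let $\gamma\subset\Lambda$ be a closed orbit with local weak stable leaf $W^s_{\rm loc}(\gamma)$. If the pull-back of $u\in\Res(U)$ to $W^s_{\rm loc}(\gamma)\setminus\gamma$ vanishes, then $u=0$. The same holds for $\Res_*(U)$ and $W^u_{\rm loc}(\gamma)\setminus\gamma$.
\end{prop}

\begin{proof}
It suffices to treat $\Res(U)$, since we may reverse time. By invariance, the pull-back vanishes on $(W^s(\gamma)\cap U)\setminus\gamma$. This set accumulates on every other closed orbit $\gamma'\subset\Lambda$. By continuity of restrictions and invariance, the pull-back vanishes on $W^s(\gamma')\cap U$. The orbits $\gamma'$ are dense in $\Lambda$, so the same argument shows that it vanishes on all the leaves of $\Gamma:=W^s(\Lambda)\cap U$.

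If $\Lambda$ is an attractor, then $\Gamma=U$. Moreover $u$ is supported in $\Lambda$, because every other backward orbit in $U$ reaches $\partial_-U$. We extend $u$ by zero and apply Lemma \ref{lem:leaves}. This covers the transitive case.

Otherwise write $u=\theta+dF$ as in Lemma \ref{lem:coh}. On each leaf of $\Gamma$ we have $dF=-\theta$, so the restriction of $F$ to the leaf is smooth. These restrictions define a function $F_0$ on $\Gamma$, which vanishes near $\partial_-U$. It is continuous, since $F_0(q)$ is a smooth average of $F$ over the local leaf of $q$, corrected by an integral of $\theta$.

Let $q,q'\in\Lambda$ be joined by a short strong unstable arc. The quantity
\[
F_0(q')-F_0(q)+\int_q^{q'}\theta
\]
is unchanged by the backward flow and tends to zero under it, so it vanishes. Thus, for any local primitive $\Theta$ of $\theta$, the function $F_0+\Theta$ is locally constant along stable leaves, and along unstable leaves within $\Lambda$. By the local product structure it is locally constant on $\Lambda$. It is then locally constant on the union of the local stable leaves of $\Lambda$ and, by invariance, on $\Gamma$.

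It follows that $-F_0$ extends to a primitive of $\theta$ on a neighbourhood of the compact set $\Gamma\cup\partial_-U$, and this primitive vanishes near $\partial_-U$. The backward flow, stopped at $\partial_-U$, deforms $\overline U$ into any such neighbourhood while fixing $\partial_-U$. Hence $[\theta]=0$, and $u=0$ by Lemma \ref{lem:coh}.
\end{proof}

\section{Passage near a closed orbit}\label{sec:orbit}

Fix a closed orbit $\gamma\subset U$ and a small transverse disc $D$ centred on it. Choose coordinates $(x,y)$ on $D$ in which the local stable and unstable leaves of $\gamma$ are $\{y=0\}$ and $\{x=0\}$. Let $\mathcal R$ be the local return map and $T(\cdot)$ the return time, so that $T(0)=l_\gamma$. We work in a small square $Q=[-\delta,\delta]^2$ and in the flow box $\{\varphi_t(z):z\in Q,\ 0\leq t\leq\varepsilon\}$, with coordinates $(t,x,y)$ and $\varepsilon$ small. For small $\delta$, the orbit of $z\in Q$ does not meet $Q$ at any time in $(0,T(z))$.

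\subsection{Cross coordinates}
Following Shilnikov \cite{Sh67}, we write the relation $(x_1,y_1)=\mathcal R(x_0,y_0)$ as
\[
x_1=\mathsf X(x_0,y_1),\qquad y_0=\mathsf Y(x_0,y_1).
\]
Here $\mathsf X(0,\cdot)=0$ and $\mathsf Y(\cdot,0)=0$. For small $\delta$, both functions have Lipschitz constant at most some $\kappa<1$ on $Q$, in the maximum norm. In particular $|x_1|\leq\kappa|x_0|$ and $|y_0|\leq\kappa|y_1|$.

\begin{lemma}\label{lem:cross}
For $(x,y)\in Q$ and $n\geq1$ there is a unique orbit $z_j=(x_j,y_j)$, $0\leq j\leq n$, of $\mathcal R$ in $Q$ with $x_0=x$ and $y_n=y$. Put $\Phi_n(x,y)=z_0$, $\Psi_n(x,y)=z_n$ and $T_n=\sum_{j<n}T(z_j)$. As $n\to\infty$,
\[
\Phi_n\to(x,0),\qquad\Psi_n\to(0,y),\qquad T_n-nl_\gamma=O(1)\qquad\text{in }C^\infty(Q).
\]
\end{lemma}

\begin{proof}
The equations $x_{j+1}=\mathsf X(x_j,y_{j+1})$, $y_j=\mathsf Y(x_j,y_{j+1})$ form a fixed point problem for a $\kappa$-contraction of $[-\delta,\delta]^{2n}$. In the maximum norm, the derivatives of this contraction are bounded independently of $n$. So the solution is unique, and all its derivatives in $(x,y)$ are bounded uniformly in $j$ and $n$. Also $|x_j|\leq\kappa^j\delta$ and $|y_j|\leq\kappa^{n-j}\delta$. Interpolating between $C^0$ and $C^{2m}$ gives $\|x_j\|_{C^m}\leq C_m\kappa^{j/2}$ and $\|y_j\|_{C^m}\leq C_m\kappa^{(n-j)/2}$. All three claims follow.
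\end{proof}

The maps $\Phi_n$ and $\Psi_n$ are embeddings, and $\Psi_n=\mathcal R^n\circ\Phi_n$. From now on $n$ is even, so that they preserve orientation.

Call $g\in C_c^\infty(\R;\R)$ \emph{narrow} if it is supported in $\{\kappa a<|x|<a\}$ for some $a\in(0,\delta)$. For narrow $g$ and $g^*$, consider the orbit segments from $\Phi_n(x,y)$ to $\varphi_\varepsilon(\Psi_n(x,y))$, where $(x,y)\in\supp g\times\supp g^*$. We call their union a \emph{tube of length} $n$, and its part beyond $\Psi_n$ the \emph{exit box}.

Two segments that meet lie on the same orbit of $\mathcal R$ in $Q$. Such an orbit has at most one point with $x\in\supp g$, so the segments of a single tube are disjoint. Now fix a finite family of narrow functions. If segments of two tubes meet, their initial points are a bounded number of steps apart, and so are their final points. Hence there is $C_0$ such that
\begin{equation}\label{eq:disjoint}
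\text{tubes whose lengths differ by at least $C_0$ are disjoint.}
\end{equation}

\subsection{The rank one limit}
For $a\in C_c^\infty((0,\varepsilon)\times\operatorname{int}Q)$ and $w\in\D^1(U)$, define a 1-form supported in the flow box, with no $dt$ component, by
\[
\A_n[a]w=(\Psi_n)_*\big(a(t,\cdot)\,\Phi_n^*w\big).
\]
The pull-back is defined because the conormal bundle of $D$ avoids $E_u^*$. Since $\mathcal R$ preserves the unstable line field on $D$, we have $\A_n[a]w\in\D^1(U)$. Fix $\rho\in C_c^\infty((0,\varepsilon))$ with $\rho\geq0$ and $\int\rho=1$. For $w\in\D^1(U)$ and $v\in\Res_*(U)$ put
\[
w(g)=\int_{D\cap\{y=0\}}g(x)\,w,\qquad v(g^*)=\int_{D\cap\{x=0\}}g^*(y)\,v .
\]

\begin{lemma}\label{lem:limit}
Let $n\to\infty$ along a sequence of even integers.
\begin{enumerate}
\item If $w_n$ is bounded in $\D^1(U)$, and $a_n$ is bounded in $C^\infty$ with support in a fixed compact set, then $\A_n[a_n]w_n$ is bounded in $\D^1(U)$.
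\item If $a=\rho(t)g(x)g^*(y)$, $w\in\D^1(U)$ and $v\in\Res_*(U)$, then $\langle\A_n[a]w,v\rangle\to w(g)\,v(g^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Pull $w_n$ back to $D$ and cut it off to a small neighbourhood of $Q$. The Fourier transform $W_n(\eta_1,\eta_2)$ of the result is polynomially bounded, uniformly in $n$. For small $\delta$, the conormal to the unstable line field is close to $\R\,dx$, so $W_n$ decays rapidly in $\{|\eta_2|\geq|\eta_1|\}$, again uniformly.

Let $\chi$ be a test function. Changing variables by $\Psi_n$, we see that the Fourier transform of $\chi\A_n[a_n]w_n$ at $(\xi_0,\xi_1,\xi_2)$ is a finite sum of terms
\[
\int W_n(\eta)\,I_n(\xi,\eta)\,d\eta,\qquad
I_n=\int \beta_n\,e^{i(\eta_1x+\eta_2y_0-\xi_0t-\xi_1x_n-\xi_2y)}\,dt\,dx\,dy .
\]
The amplitudes $\beta_n$ are bounded in $C^\infty$ and have fixed compact support. The functions $y_0$ and $x_n$ of $(x,y)$ tend to zero in $C^\infty$, by Lemma \ref{lem:cross}. The gradient of the phase is therefore
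\[
(-\xi_0,\eta_1,-\xi_2)+o(1)(|\eta_2|+|\xi_1|).
\]

Put $r=|(\xi_0,\xi_2)|$, fix $c>0$, and suppose $r\geq c|\xi_1|$. Where $|\eta_2|\leq|\eta_1|+r$, the gradient has size comparable to $|\eta_1|+r$ once $n$ is large, and the higher derivatives of the phase are $O(|\eta_1|+r)$. So $I_n=O((1+|\eta_1|+r)^{-\infty})$ there. Where $|\eta_2|>|\eta_1|+r$, we use $I_n=O(1)$ and the rapid decay of $W_n$. Altogether, the Fourier transform is $O((1+r)^{-\infty})$ in the cone $r\geq c|\xi_1|$, uniformly for $n\geq n(c)$.

Taking $\xi=0$ gives weak boundedness. The supports of $\A_n[a_n]w_n$ shrink to $\{x=0\}$, where $E_u^*=\R\,dx$. So if $\supp\chi\times V$ avoids $E_u^*$, then either $\chi\A_n[a_n]w_n=0$ for large $n$, or $V$ lies in a cone $r\geq c|\xi_1|$. This proves (1).

(2) The same bounds with $\xi=0$ justify passing to the limit by dominated convergence. They show that $\A_n[a]w$ converges weakly to
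\[
w(g)\,\rho(t)\,g^*(y)\,\delta_0(x)\,dx .
\]
By (1), the convergence holds in $\D^1(U)$, so we may pair with $v$. Since $v$ does not depend on $t$ in the flow box, the limit is $w(g)v(g^*)$. Here the box is oriented by $dt\wedge dx\wedge dy$, which we may arrange by reversing $x$.
\end{proof}

\section{Time changes}\label{sec:time}

Fix a block $U$. In this section $\D=\D^1(U)$ and $b=\dim\Res(U)$. Let $u_1,\dots,u_b$ and $v_1,\dots,v_b$ be real bases of $\Res(U)$ and $\Res_*(U)$.

\subsection{Reduction to a matrix}
Consider the equation
\begin{equation}\label{eq:chain}
(P+sf)\,u(s)\equiv0\pmod{s^k},\qquad u(s)\in\D[s]/(s^k).
\end{equation}
Its solutions are the Jordan chains of $f^{-1}P$, and each is determined by its coefficient of $s^{k-1}$. So the space of solutions has dimension $\dim\ker(f^{-1}P)^k$. We count solutions by a formal Lyapunov-Schmidt reduction.

\begin{lemma}\label{lem:LS}
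Let $B(s)$ be a formal power series of linear operators on $\D$, and put
\[
\mathbf M_{ij}(s)=\big\langle B(s)(1+sGB(s))^{-1}u_i,\,v_j\big\rangle .
\]
The solutions of $(P+sB(s))u\equiv0\pmod{s^k}$ are in linear bijection with the row vectors $p\in(\mathbb C[s]/(s^k))^b$ such that $s\,p\,\mathbf M(s)\equiv0\pmod{s^k}$.
\end{lemma}

\begin{proof}
Let $u$ be a solution. Then $sBu=-Pu$ annihilates $\Res_*(U)$, so $P(1+sGB)u=0$. Thus $(1+sGB)u=\sum p_iu_i$, and $\langle sBu,v_j\rangle=0$ is the stated equation for $p$. Conversely, given such a $p$, put $u=(1+sGB)^{-1}\sum p_iu_i$. Then $sBu$ annihilates $\Res_*(U)$, and so $Pu=-PG(sBu)=-sBu$.
\end{proof}

Taking $B=f$ and $k=2$, we recover the pairing criterion of \cite{CP20}:
\begin{equation}\label{eq:criterion}
f^{-1}P\text{ is semisimple at zero on }\D\iff\det\big(\langle fu_i,v_j\rangle\big)\neq0 .
\end{equation}

\subsection{Generic semisimplicity}
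In this subsection and the next, $\Lambda$ is not a single closed orbit. Fix a closed orbit $\gamma\subset\Lambda$. If $u\in\Res(U)$ satisfies $u(g)=0$ for all narrow $g$, then its pull-back to $W^s_{\rm loc}(\gamma)\setminus\gamma$ vanishes, and $u=0$ by Proposition \ref{prop:injective}. The same applies to $\Res_*(U)$. We can therefore choose narrow functions $g_i$, $g_j^*$ and real bases such that
\begin{equation}\label{eq:dual}
u_i(g_j)=v_i(g_j^*)=\delta_{ij}.
\end{equation}
Let $h_{ijn}\in C_c^\infty(U)$ be the function supported in the exit box of the tube $(g_i,g_j^*,n)$ and given there by
\[
h_{ijn}\big(\varphi_t\Psi_n(x,y)\big)=\rho(t)g_i(x)g_j^*(y).
\]

\begin{prop}\label{prop:onto}
The map $f\mapsto(\langle fu_i,v_j\rangle)$ sends $C_c^\infty(U;\R)$ onto the real $b\times b$ matrices.
\end{prop}

\begin{proof}
For $u\in\Res(U)$, invariance gives $h_{ijn}u=\A_n[\rho g_ig_j^*]u$. By Lemma \ref{lem:limit}(2) and \eqref{eq:dual}, the matrix of $h_{ijn}$ converges to the elementary matrix with entry $1$ in position $(i,j)$. The image is a linear subspace, so it contains all these limits.
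\end{proof}

\subsection{Prescribing the Jordan blocks}

\begin{prop}\label{prop:blocks}
Let $k_1,\dots,k_b\geq1$ and $0<\eta<1$. There is $h\in C_c^\infty(U;\R)$ with $|h|<\eta$ such that $(1+h)^{-1}P$ has Jordan blocks at zero of sizes $k_1,\dots,k_b$ on $\D$.
\end{prop}

\begin{proof}
We may assume $b\geq1$. Put $K=\max k_i$.

\emph{Step 1: the perturbation.} We use real parameters $c=(c_{ijl})$, with $1\leq i,j\leq b$ and $1\leq l\leq K$, and two large integers $m$ and $N$. We will fix $m$ first and then let $N\to\infty$. For each index $\nu=(i,j,l,r)$ with $1\leq r\leq m$, choose an even integer
\[
n_\nu=lN+O(1),
\]
so that any two of these differ by at least $C_0$. The error may depend on $m$. Set
\[
h=\sum_\nu\frac{c_{ijl}}{m}\,h_{ijn_\nu}.
\]
By \eqref{eq:disjoint}, the tubes $(g_i,g_j^*,n_\nu)$ are disjoint. Hence
\begin{equation}\label{eq:small}
\|h\|_\infty\leq C|c|/m,
\end{equation}
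with $C$ independent of $m$ and $N$.

\emph{Step 2: a non-local form of the equation.} The functions $h_{ijn}$ have large derivatives, so we replace multiplication by $h$ with operators to which Lemma \ref{lem:limit} applies. Put $\psi_\nu=m^{-1}c_{ijl}\,g_i(x)g_j^*(y)$ and $\varrho(t)=\int_0^t\rho$, and define
\[
e_\nu(s)=\exp\big(-s(T_{n_\nu}+t+\varrho(t)\psi_\nu)\big),\qquad
B(s)=1+\sum_\nu\A_{n_\nu}[\rho\,\psi_\nu\,e_\nu(s)] .
\]
We claim that, modulo any power of $s$, the equations
\begin{equation}\label{eq:two}
(P+s+sh)u=0\qquad\text{and}\qquad(P+sB(s))u=0
\end{equation}
have the same solutions.

The additional terms in both equations are supported in the exit boxes. Since the tubes are disjoint, a solution of either equation satisfies $(P+s)u=0$ near the part of each tube that precedes its exit box. Near the exit box of index $\nu$, define
\[
u'=(\Psi_{n_\nu})_*\big(e_\nu(s)\,\Phi_{n_\nu}^*u\big).
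\]
Then $u'=u$ at $t=0$, and
\[
(\partial_t+s)u'=-sh\,u'=-s(B(s)-1)u .
\]
Whichever equation in \eqref{eq:two} holds for $u$, uniqueness for linear differential equations in $t$ gives $u=u'$ near the box. Therefore $hu=(B(s)-1)u$, and the other equation holds too. This proves the claim.

Let $\mathbf M^N(s)$ be the matrix that Lemma \ref{lem:LS} associates with $B(s)$. By \eqref{eq:chain}, it determines the Jordan blocks of $(1+h)^{-1}P$. Its coefficients are real.

\emph{Step 3: rescaling.} Put $s=\sigma/N$. By Lemma \ref{lem:cross}, for each power of $\sigma$,
\[
e_\nu(\sigma/N)=e^{-l\,l_\gamma\sigma}+O(N^{-1})\qquad\text{in }C^\infty .
\]
Fix $c$. By Lemma \ref{lem:limit}(1), each $\sigma$-coefficient of $B(\sigma/N)$ maps bounded sequences in $\D$, indexed by $N$, to bounded sequences. So does $G$. In the expansion
\[
B(1+sGB)^{-1}=B-\frac{\sigma}{N}BGB+\frac{\sigma^2}{N^2}BGBGB-\cdots,
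\]
only finitely many terms contribute to a given power of $\sigma$, and all but the first contribute $O(N^{-1})$ to $\mathbf M^N$. Lemma \ref{lem:limit} and \eqref{eq:dual} now give, for each power of $\sigma$,
\begin{equation}\label{eq:Mlimit}
\mathbf M^N_{ij}(\sigma/N)\longrightarrow\langle u_i,v_j\rangle+\sum_{l=1}^Kc_{ijl}\,e^{-l\,l_\gamma\sigma}\qquad\text{as }N\to\infty .
\end{equation}
The limit does not depend on $m$.

\emph{Step 4: choice of the parameters.} Let $J_N(c)\in\R^{b^2K}$ be the list of the coefficients of $\sigma^0,\dots,\sigma^{K-1}$ in $\mathbf M^N(\sigma/N)$. The maps $J_N$ are polynomial in $c$, of degree bounded independently of $N$. So the pointwise convergence $J_N\to J_\infty$ in \eqref{eq:Mlimit} holds in $C^1$ on compact sets. By the Vandermonde determinant, $J_\infty$ is an affine isomorphism.

Let $c^\infty$ be the point at which the limit in \eqref{eq:Mlimit} equals $\diag(\sigma^{k_i-1})$ modulo $\sigma^K$. Fix $m$ with $C(|c^\infty|+1)/m<\eta$. For large $N$, the inverse function theorem gives $c$ with $|c-c^\infty|<1$ and $J_N(c)=J_\infty(c^\infty)$. For this $c$ we have $|h|<\eta$ by \eqref{eq:small}, and
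\[
s\,\mathbf M^N(s)\equiv\diag\big(N^{k_i-1}s^{k_i}\big)\pmod{s^{K+1}} .
\]
By Lemma \ref{lem:LS},
\[
\dim\ker\big((1+h)^{-1}P\big)^k=\sum_i\min(k,k_i)\qquad\text{for }1\leq k\leq K+1 .
\]
The kernels stabilise at $k=K$, and the Jordan blocks have the required sizes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jordan}]
Take $U=\Lambda=M$. By Proposition \ref{prop:onto}, the distributions $\alpha\wedge u_i\wedge v_j$ are linearly independent, which gives (1). The same proposition shows that the determinant in \eqref{eq:criterion} is a non-zero polynomial in finitely many continuous linear functionals of $f$. It is therefore non-zero on an open and dense set, which gives (2). For (3), apply Proposition \ref{prop:blocks} to $X/f_0$, where $f_0>0$ is arbitrary, and take $f=f_0(1+h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeta}]
A time change does not alter the blocks or the spaces $\Res(U_\Lambda)$. Let $m_\Lambda(f)$ be the dimension of the generalised kernel of $f^{-1}P$ on $\D^1(U_\Lambda)$. By \eqref{eq:order} and Lemmas \ref{lem:block} and \ref{lem:coh},
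\begin{equation}\label{eq:excess}
\ord_0\zeta_{X/f}=n(X)+\sum_\Lambda\big(m_\Lambda(f)-b(\Lambda)\big).
\end{equation}
Each summand is non-negative and depends only on $f|_{U_\Lambda}$. It vanishes identically if $b(\Lambda)=0$.

Suppose $\Lambda$ is a single closed orbit $\gamma$. It is neither an attractor nor a repeller, and $\Gamma=W^s(\gamma)\cap U$ is an open annulus. The deformation at the end of the proof of Proposition \ref{prop:injective} gives $H^1(\overline U,\partial_-U)\cong H^1_c(\Gamma)$, so $b(\Lambda)=1$. Hence $\Res(U)$ and $\Res_*(U)$ are spanned by the currents of integration $u$ and $v$ over $W^u(\gamma)\cap U$ and $W^s(\gamma)\cap U$. These surfaces meet transversally along $\gamma$ and nowhere else, so
\[
\langle fu,v\rangle=\pm\int_\gamma f\,dt\neq0 .
\]
By \eqref{eq:criterion}, the summand of $\Lambda$ in \eqref{eq:excess} vanishes for every $f$. This proves (3).

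For any other basic set, the summand vanishes on an open and dense set of $f$, by \eqref{eq:criterion} and Proposition \ref{prop:onto}. There are finitely many basic sets, so (1) follows.

For (2), start from any $f_0$ for which all the summands vanish. Apply Proposition \ref{prop:blocks} to $X/f_0$ in the block of the given basic set, with sizes $(1+n-n(X),1,\dots,1)$. This changes only the summand of that basic set, which becomes $n-n(X)$.
\end{proof}

\section{Examples with zero helicity}\label{sec:ex}

We use the Handel-Thurston surgery \cite{HT80} in the form given by Foulon and Hasselblatt \cite{FH13}, from whom we also take the correction of the contact form below. They concentrate the twist on a thin annulus in order to obtain a contact flow. We spread it out and compute the helicity.

\subsection{The surgery}
Let $\Sigma$ be a closed oriented hyperbolic surface. On its unit sphere bundle $S\Sigma$, let $X$ be the geodesic vector field and $\alpha$ the contact form, and put $\Omega=\alpha\wedge d\alpha$. We orient $S\Sigma$ by $\Omega$, so that $\int\Omega=4\pi^2|\chi(\Sigma)|$.

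Let $c:\R/\ell\mathbb Z\to\Sigma$ be a simple closed geodesic of length $\ell$. The vectors
\[
v=\cos\theta\,\dot c(r)+\sin\theta\,i\dot c(r),\qquad0<\theta<\pi,
\]
where $i$ is rotation by $\pi/2$, form an annulus $A$ transverse to $X$. We use $(r,w)$ with $w=\cos\theta$ as coordinates on $A$. In the associated flow box, $\alpha=dt+w\,dr$ and $\Omega=dt\wedge dw\wedge dr$.

Fix an integer $n\geq1$ and an even function $p\in C_c^\infty((-1,1))$ with $p\geq0$ and $\int p=1$. The map
\[
\Delta(r,w)=\Big(r+n\ell\int_{-1}^wp,\ w\Big)
\]
preserves $dw\wedge dr$ and is the identity outside a compact subset of $A$. Cut $S\Sigma$ along $A$ and reglue it so that an orbit arriving at $z\in A$ continues from $\Delta(z)$. The resulting closed manifold $M$ has a chart $(t,z)$ which represents $\varphi_t(z)$ for $t<0$ and $\varphi_t(\Delta z)$ for $t>0$. The vector field $X$ and the forms $\Omega$ and $\omega=\iota_X\Omega=d\alpha$ are smooth on $M$.

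\begin{prop}\label{prop:surgery}
The flow of $X$ on $M$ is Anosov, with orientable stable and unstable bundles. It preserves $\Omega$, it is null-homologous, and
\begin{equation}\label{eq:helicity}
\mathcal H(X)=4\pi^2|\chi(\Sigma)|-n\ell^2\int_{-1}^1w^2p(w)\,dw .
\end{equation}
\end{prop}

\begin{proof}
The Anosov property is proved by the usual cone argument. We recall it because the direction of the twist determines the sign in \eqref{eq:helicity}. Identify $TM/\R X$ with the space of data $(J,J')$ of normal Jacobi fields, using the normal vector $iv$. Between crossings of $A$ we have $J''=J$. A vector $(\delta r,\delta\theta)$ tangent to $A$ has $J=-\sin\theta\,\delta r$ and $J'=\delta\theta$, while $\delta w=-\sin\theta\,\delta\theta$. So a crossing acts by the shear
\[
(J,J')\longmapsto\big(J+n\ell\,p(w)\sin^2\theta\,J',\ J'\big).
\]
Its coefficient is non-negative and bounded, and the number of non-trivial crossings per unit time is bounded.

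Hence the flow maps the quadrant $\{J,J'\geq0\}$ into itself, strictly and uniformly after time one, and multiplies $J+J'$ on it by at least $e^t$. The backward flow does the same for the quadrant $\{J\geq0\geq J'\}$ and the function $J-J'$. By the cone criterion, the cocycle on $TM/\R X$ is uniformly hyperbolic, and so the flow is Anosov. The two invariant quadrants orient the unstable and stable bundles.

Now put
\[
q(w)=n\ell\int_{-1}^ww'p(w')\,dw' .
\]
Since $p$ is even, $q$ has compact support in $(-1,1)$. In the new chart, $\alpha=dt+w\,dr$ for $t<0$, and $\alpha=dt+w\,dr+dq$ for $t>0$. Choose $\beta(t)$ equal to $0$ near $t=-\varepsilon$ and to $1$ near $t=0$. Define $\tau=\alpha+d(\beta q)$ on the part $-\varepsilon<t<0$ of the flow box, and $\tau=\alpha$ elsewhere. Then $\tau$ is smooth on $M$ and $d\tau=\omega$. We have $\tau(X)=1+\beta'(t)q(w)$ on that part of the box, and $\tau(X)=1$ elsewhere. Therefore
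\[
\mathcal H(X)=\int_M\Omega+\ell\int_{-1}^1q\,dw=4\pi^2|\chi(\Sigma)|-\ell\int_{-1}^1w\,q'(w)\,dw,
\]
which is \eqref{eq:helicity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:helicity}]
Choose $n$ with $n\ell^2>4\pi^2|\chi(\Sigma)|$. The admissible functions $p$ form a convex set, and they can be concentrated near $0$ or near $\pm1$. So $\int w^2p\,dw$ takes every value in $(0,1)$, and we can choose $p$ so that \eqref{eq:helicity} vanishes.
\end{proof}

As $p$ varies, the helicity takes both signs on a fixed manifold. By \eqref{eq:CP} and Theorem \ref{thm:zeta}, the generic order of vanishing of the zeta function among time changes jumps from $b_1(M)-2$ to $b_1(M)-1$ exactly where the helicity is zero.

\end{document}
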